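\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Per}{\operatorname{Per}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\vol}{\operatorname{Vol}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Isospectral potentials on flat tori]{Isospectral analytic potentials on arbitrary flat tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Eskin, Ralston and Trubowitz showed in 1984 that the periodic spectrum of a real-analytic potential determines its whole Floquet spectrum, provided that no sphere about the origin contains more than two points of the lattice. We remove this hypothesis, in every dimension: two real-analytic potentials on flat tori with the same spectrum have, after an orthogonal change of variables, the same periods and the same Floquet spectrum. If the potential has no periods outside the lattice, then its spectrum determines both the torus and the band structure, up to isometry.

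The proof separates the contributions of the different lattice points on a sphere, by applying Poisson summation to invariants read off from the bottom of the spectrum.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background and motivation}
Let $\Gamma\subset\R^n$ be a lattice, with dual $\Gamma^*=\{\xi:\ \xi\cdot\Gamma\subseteq2\pi\Z\}$, and let
\[
V(x)=\sum_{\xi\in\Gamma^*}\widehat V(\xi)e^{i\xi\cdot x}
\]
be a potential on the torus $\R^n/\Gamma$. All our potentials are real-valued. For $k\in\C^n$ we put
\[
H_V(k)=(D+k)^2+V,\qquad D=-i\nabla,
\]
acting on $L^2(\R^n/\Gamma)$, where $k^2$ means $k\cdot k$. For real $k$ let $\Spec_k(\Gamma,V)$ be the list of its eigenvalues, with multiplicity. Thus $\Spec_0(\Gamma,V)$, the \emph{periodic spectrum}, is the spectrum of $-\Delta+V$ on the torus. The function $k\mapsto\Spec_k(\Gamma,V)$ is the \emph{Floquet spectrum}, or band structure.

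For $n=1$ the periodic spectrum determines Hill's discriminant, and hence the Floquet spectrum. From now on $n\ge2$. The basic result is then due to Eskin, Ralston and Trubowitz \cite{ERT}: if
\begin{equation}\label{eq:simple}
\gamma,\gamma'\in\Gamma,\quad |\gamma|=|\gamma'|\quad\Longrightarrow\quad\gamma=\pm\gamma',
\end{equation}
then two real-analytic potentials on $\R^n/\Gamma$ with the same periodic spectrum have the same Floquet spectrum. This is what makes the Floquet invariants (see \cite{ERT,Ve} and the survey \cite{Ku}) available in the inverse problem on the torus.

Almost every lattice satisfies \eqref{eq:simple}, but $\Z^n$ does not, and neither does any lattice with a symmetry other than $\pm1$. The condition is needed in \cite{ERT} because the trace formula gives only the \emph{sum} of the contributions of the lattice points on each sphere. For $\Z^n$ with $n\geq 3$, a sphere of radius $R$ carries on average about $R^{n-2}$ of them. Related work includes the following:

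--- Gordon and Kappeler \cite{GK} studied the isospectral sets of special classes of potentials, in particular the separable ones.

--- Guillemin \cite{Gu} and Gordon, Guerini, Kappeler and Webb \cite{GGKW} treated Schr\"odinger operators on line bundles over tori, again assuming \eqref{eq:simple}.

--- When $V=0$ the spectrum need not even determine the lattice, as shown by Milnor \cite{Mi} for $n=16$ and by Schiemann \cite{Sc} for $n=4$.

\subsection{Arbitrary lattices}
Let $\Per(V)\supseteq\Gamma$ be the group of all periods of $V$. Our main result makes no assumption on the lattice, and allows the two tori to be different.

\begin{theorem}\label{thm:main}
Let $V$ and $W$ be real-analytic potentials on $\R^n/\Gamma$ and $\R^n/\Gamma'$, and suppose that
\begin{equation}\label{eq:iso}
\Spec_0(\Gamma,V)=\Spec_0(\Gamma',W).
\end{equation}
Then there exists $g\in O(n)$ such that $\Per(W\circ g)=\Per(V)$ and
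\[
\Spec_k(\Gamma,W\circ g)=\Spec_k(\Gamma,V)\qquad\text{for all }k\in\R^n.
\]
\end{theorem}

Usually $\Per(V)=\Gamma$; this holds, for instance, if $\widehat V$ is non-zero at each vector of some basis of $\Gamma^*$. In that case $g$ is an isometry between the tori.

\begin{corollary}\label{cor:primitive}
If $\Per(V)=\Gamma$ in Theorem \ref{thm:main}, then $\Gamma'=g\Gamma$ and
\[
\Spec_{gk}(\Gamma',W)=\Spec_k(\Gamma,V)\qquad\text{for all }k\in\R^n.
\]
\end{corollary}

Thus Milnor's phenomenon never occurs among real-analytic potentials without extra periods. For $\Gamma=\Gamma'=\Z^n$, the spectrum of such a potential determines its band structure up to a signed permutation of the coordinates, which is clearly unavoidable. If there are extra periods then $g$ cannot always be chosen to preserve the lattice (see section \ref{sec:best}), but the ambiguity remains finite.

\begin{corollary}\label{cor:finite}
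On any flat torus, the real-analytic potentials with a given periodic spectrum have only finitely many different Floquet spectra. In particular, the Floquet spectrum is constant along any isospectral path of real-analytic potentials that is continuous in the uniform norm.
\end{corollary}

In the separable case the isospectral set can be written down.

\begin{corollary}\label{cor:separable}
Let $V(x)=v_1(x_1)+\dots+v_n(x_n)$, where each $v_j$ is real-analytic with least period $1$. A real-analytic potential on $\R^n/\Z^n$ is isospectral to $V$ if and only if, after permuting the coordinates, it equals $w_1(x_1)+\dots+w_n(x_n)$ with each $w_j$ isospectral to $v_j$ on $\R/\Z$.
\end{corollary}

As in \cite{ERT}, analyticity is used in an essential way, and we make no claim about potentials that are merely smooth.

\subsection{Outline of the paper}
We attach to $V$ a sequence of homogeneous polynomials, the Taylor coefficients of the Legendre transform of its lowest band. In section \ref{sec:main} we deduce Theorem \ref{thm:main} and its corollaries from three propositions. The first, proved in section \ref{sec:sphere}, says that the periodic spectrum determines the values of these polynomials at the individual lattice points of each sphere, though not which point carries which values. The second, proved in section \ref{sec:rank}, says that the polynomials are as independent as they can be; this will force the unknown relabelling of the lattice points to be linear on a set of positive density. The third, proved in section \ref{sec:bands}, recovers all the bands from the lowest one. Section \ref{sec:best} contains an example.

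\section{Proof of Theorem \ref{thm:main} and its corollaries}\label{sec:main}

\subsection{The lowest band}
For real $k$ let $\lambda_V(k)$ be the least eigenvalue of $H_V(k)$, and put $E_V=\lambda_V(0)$. The function $\lambda_V$ is even, the eigenvalue $E_V$ is simple, and by Kirsch and Simon \cite{KS}
\begin{equation}\label{eq:KS}
\lambda_V(k)-E_V\gg\operatorname{dist}(k,\Gamma^*)^2 .
\end{equation}
So $\lambda_V$ is analytic near $0$, with positive definite Hessian.

For $y\in\R^n$ the operator $H_V(iy)=-\Delta+2y\cdot\nabla+V-|y|^2$ has real coefficients. By the Krein--Rutman theorem it has a \emph{principal eigenvalue}: this is real and algebraically simple, has the least real part of all the eigenvalues, and has positive eigenfunctions for both the operator and its adjoint. It lies within $\|V\|_\infty$ of $-|y|^2$, and moves by at most $\|V-\widetilde V\|_\infty$ if $V$ is replaced by $\widetilde V$. It continues the germ of $\lambda_V$ at $0$ analytically along $i\R^n$, and we denote it by $\lambda_V(iy)$. In particular this germ does not depend on the choice of a lattice of periods.

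Let $F_V\subseteq\Gamma^*$ be the group generated by the $\xi$ with $\widehat V(\xi)\ne0$. The groups $F_V$ and $\Per(V)$ are each other's annihilators. Let $U_V$ be the real span of $F_V$, and $\pi_V$ the orthogonal projection onto it. Then $\Gamma\cap U_V^\perp$ is a lattice in $U_V^\perp$, and $\pi_V\Gamma$ is a lattice in $U_V$. For small $k$ the lowest eigenfunction is invariant under translation by $U_V^\perp$, so that $\lambda_V(k)-k^2$ depends only on $\pi_Vk$.

For small $v\in\R^n$ define the Legendre transform
\[
\lambda_V^*(v)=\max_{k\text{ near }0}\big(k\cdot v-\lambda_V(k)\big).
\]
It is analytic, and $\nabla\lambda_V^*$ is the inverse of $\nabla\lambda_V$. We write its Taylor series as
\begin{equation}\label{eq:Pdef}
\lambda_V^*(v)=-E_V+\frac{|v|^2}4+\sum_{j\ge2}P_{V,j}(v),
\end{equation}
where $P_{V,j}$ is a homogeneous polynomial of degree $j$, which depends only on $\pi_Vv$.

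\begin{proposition}\label{prop:match}
Under the hypotheses of Theorem \ref{thm:main}, the two tori have the same volume and $E_V=E_W$. For every $\gamma\in\Gamma$ there exists $\gamma'\in\Gamma'$ such that
\[
|\gamma'|=|\gamma|\qquad\text{and}\qquad P_{W,j}(\gamma')=P_{V,j}(\gamma)\quad\text{for all }j\ge2.
\]
\end{proposition}

\begin{proposition}\label{prop:rank}
There exists $v\in U_V$ for which the vectors $\nabla P_{V,j}(v)$, $j\ge2$, span $U_V$.
\end{proposition}

For the third proposition we recall some facts about Hill's operator $-d^2/ds^2+q(s)$, where $q$ has period $p$ (see \cite{MW,MO}). Let $\mathcal D(E)$ be its discriminant. The eigenvalues of $(-i\,d/ds+z)^2+q$ on $\R/p\Z$, with algebraic multiplicity, are the roots of $\mathcal D(E)=2\cos pz$. The zeros of $\mathcal D'$ are real, and $\mathcal D'\ne0$ at the bottom of the spectrum and at the ends of each open gap. There is a function $\kappa_q(E)$, the \emph{quasi-momentum}, holomorphic with positive imaginary part for $\Im E>0$ and continuous for $\Im E\geq 0$, such that $\mathcal D=2\cos p\kappa_q$. It vanishes at the bottom of the spectrum, is real precisely on the spectrum, and has real part $\pi m/p$ on the closure of the $m$th gap. It does not depend on the choice of $p$.

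Borg \cite{Bo} proved that $q$ is constant if no gap is open, and Hochstadt \cite{Ho} that $q$ has period $p/\ell$ if the index of every open gap is divisible by $\ell$. In other words:
\begin{equation}\label{eq:BH}
\text{$F_q$ is generated by the values of $2\Re\kappa_q$ on the open gaps.}
\end{equation}
For each unit vector $e$ we define the periodic (usually constant) function
\[
q_{V,e}(s)=\sum_{\xi\in\Gamma^*\cap\R e}\widehat V(\xi)e^{i(\xi\cdot e)s}.
\]

\begin{proposition}\label{prop:bands}
Let $V$ and $W$ be real-analytic potentials, periodic with respect to possibly different lattices, such that $\lambda_V=\lambda_W$ near $0$.
\begin{enumerate}
\item For every $e$, the functions $q_{V,e}$ and $q_{W,e}$ have the same quasi-momentum. Moreover $F_V=F_W$, and so $\Per(V)=\Per(W)$.
\item For every lattice $\Gamma\subseteq\Per(V)$ and every $k\in\R^n$ we have $\Spec_k(\Gamma,V)=\Spec_k(\Gamma,W)$.
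\end{enumerate}
\end{proposition}

We will also need the following lemma. It rests on Jarn\'ik's observation \cite{Ja} that three lattice points on a slowly turning, strictly convex curve cannot be close together. Densities are taken with respect to large balls centred at the origin.

\begin{lemma}\label{lem:linear}
Let $f$ be a real-analytic function on an open convex cone $\mathcal C\subset\R^r$, homogeneous of degree one, and let $\mathcal C_1\subset\mathcal C\cup\{0\}$ be a closed cone. If $f$ takes integer values on a set $\mathcal A\subseteq\Z^r\cap\mathcal C_1$ of positive upper density, then $f$ is linear.
\end{lemma}

\subsection{The deductions}

\begin{proof}[Proof of Theorem \ref{thm:main} assuming Propositions \ref{prop:match}--\ref{prop:bands} and Lemma \ref{lem:linear}]
Write $U,\pi$ for $U_V,\pi_V$ and $U',\pi'$ for $U_W,\pi_W$, and let $L=\pi\Gamma$, $L'=\pi'\Gamma'$. It suffices to find a linear isometry $g$ of $U$ onto $U'$ such that
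\begin{equation}\label{eq:goal}
P_{W,j}\circ g=P_{V,j}\qquad\text{for all }j\ge2.
\end{equation}
Indeed, extend $g$ to an element of $O(n)$. By \eqref{eq:Pdef} we have $\lambda_W^*\circ g=\lambda_V^*$, so that $\lambda_{W\circ g}=\lambda_W\circ g=\lambda_V$ near $0$, and the theorem follows from Proposition \ref{prop:bands}.

By symmetry we may assume that $r:=\dim U\ge\dim U'$, and there is nothing to prove if $r=0$. By Proposition \ref{prop:rank}, if $N$ is large then
\[
Q=(P_{V,j})_{2\le j\le N}:U\to\R^{N-1},\qquad Q'=(P_{W,j})_{2\le j\le N}:U'\to\R^{N-1}
\]
are immersions outside proper algebraic subsets $C\subset U$ and $C'\subset U'$, which are cones. Hence the preimage under $Q$ of a semialgebraic set of dimension $<r$ has dimension $<r$. As $Q(L)\subseteq Q'(U')$ by Proposition \ref{prop:match}, it follows that $\dim U'=r$. It also follows that the closure $Z$ of
\[
Q^{-1}\big(Q(C)\cup Q'(C')\big)
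\]
is a semialgebraic cone of dimension $<r$. For $a\notin Z$ the fibre $Q^{-1}(Q(a))$ is discrete, and so has at most $B$ points, with $B$ independent of $a$.

Call two points of $L$ equivalent if all the $P_{V,j}$ agree at them. For each equivalence class choose a shortest $\gamma\in\Gamma$ that projects into it, and let $\gamma'$ be as in Proposition \ref{prop:match}. The same proposition, with $V$ and $W$ interchanged, shows that no shorter vector of $\Gamma'$ gives the same values to all the $P_{W,j}$. Put $a=\pi\gamma$ and $a'=\pi'\gamma'$. There is a constant $c$ such that each $b\in L$ is the projection of a vector of $\Gamma$ of squared length $\le|b|^2+c$, and similarly for $L'$. By minimality, both $|a|^2$ and $|a'|^2$ lie in $[|\gamma|^2-c,|\gamma|^2]$. Therefore
\begin{equation}\label{eq:pairs}
\big||a|^2-|a'|^2\big|\le c\qquad\text{and}\qquad P_{W,j}(a')=P_{V,j}(a)\quad\text{for all }j\ge2.
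\end{equation}
Moreover $|a|^2\le|b|^2+c$ for every $b$ in the class of $a$. Since a class that is not contained in $Z$ has at most $B$ elements, the set $\mathcal A$ of the chosen points $a$ has positive lower density in $L$.

If $\delta>0$ is small, this remains true after we discard the $a$ for which $a/|a|$ is within $\delta$ of $Z$. For all large remaining $a$, the point $(a,a')/|a|$ lies in the compact set
\[
\{(u,u')\in U\times U':\ |u|=1,\ \operatorname{dist}(u,Z)\ge\delta,\ |u'|\le2,\ Q(u)=Q'(u')\}.
\]
At each point of this set $u'\notin C'$, so $Q'$ has an analytic local left inverse, which expresses $u'$ locally as an analytic function of $u$. We take a finite cover, apply the pigeonhole principle, and extend from the unit sphere by homogeneity. This gives cones $\mathcal C_1$, $\mathcal C$ as in Lemma \ref{lem:linear} and an analytic map $g:\mathcal C\to U'$, homogeneous of degree one, such that $a'=g(a)$ on a subset of $\mathcal A\cap\mathcal C_1$ of positive upper density.

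Lemma \ref{lem:linear}, applied to the coordinates of $g$ with respect to bases of $L$ and $L'$, shows that $g$ is linear. A non-zero homogeneous polynomial of positive degree is unbounded on every set of positive upper density. Hence \eqref{eq:pairs} implies that $g$ is an isometry and satisfies \eqref{eq:goal}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:linear}]
Suppose that $\partial_e^2f\not\equiv0$ for some $e\in\Z^r$. This function is homogeneous of degree $-1$, and its zero set has measure zero. After discarding the points of $\mathcal A$ in a narrow conical neighbourhood of that set, we may assume that $|\partial_e^2f(x)|\asymp1/|a|$ whenever $a\in\mathcal A$ is large and $x=a+O(1)$.

As $\mathcal A$ has positive upper density, there are an integer $M$ and arbitrarily large $a$ such that three of the points $a+me$, $0\le m<M$, belong to $\mathcal A$. The second divided difference of $m\mapsto f(a+me)$ at these three points is a rational number with denominator at most $M^3$. It also equals $\frac12\partial_e^2f$ at an intermediate point, and so has size $\asymp1/|a|$, a contradiction. Thus the Hessian of $f$ vanishes, and $f$ is linear by homogeneity.
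\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:primitive}]
We have $g^{-1}\Gamma'\subseteq\Per(W\circ g)=\Gamma$, and the two lattices have the same covolume. So they are equal, and $H_{W\circ g}(k)$ is unitarily equivalent to $H_W(gk)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:finite}]
Fix $V$, and let $W$ be isospectral to it on $\R^n/\Gamma$. With $g$ as in Theorem \ref{thm:main} we have $gF_V=F_W\subseteq\Gamma^*$. There are only finitely many isometric embeddings of $F_V$ in $\Gamma^*$, hence finitely many possibilities for the restriction of $g$ to $U_V$. This restriction determines the germ $\lambda_W=\lambda_V\circ g^{-1}$, because $\lambda_V(k)-k^2$ depends only on $\pi_Vk$. By Proposition \ref{prop:bands} it determines the Floquet spectrum of $W$. The last assertion follows since each eigenvalue of $H_W(k)$ depends continuously on $W$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:separable}]
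The condition is sufficient, by separation of variables. Conversely, let $W$ be isospectral to $V$. By Corollary \ref{cor:primitive}, $g$ is a signed permutation. Reflections do not change one-dimensional spectra, so we may assume that $g=1$. If $e$ is not parallel to an axis then $q_{V,e}$ is the constant $\widehat V(0)$, and so is $q_{W,e}$, by Proposition \ref{prop:bands}(1) and \eqref{eq:BH}. Thus $W$ is separable, with the same mean as $V$. If $e$ is a coordinate vector then $q_{V,e}$ and $q_{W,e}$ have the same discriminant, which gives the result.
\end{proof}

\section{Separating the lattice points on a sphere}\label{sec:sphere}

Let $K_V(t,x,y)$ be the heat kernel of $-\Delta+V$ on $\R^n$, and for $\gamma\in\Gamma$ let $I_V(\gamma,t)$ be the mean value of $K_V(t,x+\gamma,x)$ over $x\in\R^n/\Gamma$. The method of images gives
\begin{equation}\label{eq:images}
\Tr e^{-tH_V(k)}=\vol(\R^n/\Gamma)\sum_{\gamma\in\Gamma}e^{-ik\cdot\gamma}I_V(\gamma,t),
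\end{equation}
or equivalently
\begin{equation}\label{eq:inverse}
I_V(\gamma,t)=(2\pi)^{-n}\int_{\R^n/\Gamma^*}e^{ik\cdot\gamma}\,\Tr e^{-tH_V(k)}\,dk.
\end{equation}
We say that a function $f$ on $\Gamma$ and a function $f'$ on $\Gamma'$ have \emph{the same spherical sums} if
\[
\sum_{\gamma\in\Gamma,\ |\gamma|=R}f(\gamma)=\sum_{\g\in\Gamma',\ |\gamma|=R}f'(\gamma)\qquad\text{for every }R\ge0.
\]

\begin{lemma}\label{lem:heat}
Let $V$ and $W$ be real-analytic potentials on $\R^n/\Gamma$ and $\R^n/\Gamma'$.
\begin{enumerate}
\item If \eqref{eq:iso} holds, then the tori have the same volume, and $I_V(\cdot,t)$ and $I_W(\cdot,t)$ have the same spherical sums for every $t>0$.
\item If $\gamma\in\Gamma\cap\Gamma'$ and $e^{|\gamma|^2/4t}(I_V-I_W)(\gamma,t)\ll_Nt^N$ as $t\to0$, for every $N$, then $I_V(\gamma,t)=I_W(\gamma,t)$ for all $t>0$.
\end{enumerate}
\end{lemma}

The first part is the argument of \cite{ERT}, and gives their theorem when \eqref{eq:simple} holds. To go further we use the next lemma, which says that an identity between spherical sums of polynomials survives dilation. For rational lattices this reflects the linear independence of quasimodular forms of different weights (cf.\ \cite{KZ}).

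\begin{lemma}\label{lem:dilate}
Let $\Gamma$ and $\Gamma'$ have the same covolume, and suppose that polynomials $A$ on $\Gamma$ and $A'$ on $\Gamma'$ have the same spherical sums. Then so do $\gamma\mapsto A(s\gamma)$ and $\gamma\mapsto A'(s\gamma)$, for every $s\in\R$.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{prop:match} assuming Lemmas \ref{lem:heat} and \ref{lem:dilate}]
The volumes agree by Lemma \ref{lem:heat}. Let $N_V(k,E)$ be the number of eigenvalues of $H_V(k)$ that are $\le E$. By Lemma \ref{lem:heat}, \eqref{eq:inverse} and the uniqueness of Laplace transforms, the spherical sums of
\[
\gamma\mapsto\int_{\R^n/\Gamma^*}e^{ik\cdot\gamma}N_V(k,E)\,dk
\]
agree with the corresponding sums for $W$, for every $E$. Taking $R=0$ we find that $E_V=E_W$.

Now take $E=E_V+\epsilon^2$ with $0<\epsilon<\epsilon_0$, where $\epsilon_0$ is small in terms of $V$ and $W$. By \eqref{eq:KS} and the simplicity of $E_V$, the function $N_V(\cdot,E)$ is, modulo $\Gamma^*$, the indicator function of
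\[
\Omega_V(\epsilon)=\{k\text{ near }0:\ \lambda_V(k)\le E_V+\epsilon^2\}.
\]
This is a symmetric convex body, whose boundary is analytic and positively curved. For $v\in\R^n$ put
\[
\Phi_V(\epsilon,v)=\int_{\Omega_V(\epsilon)}e^{ik\cdot v}\,dk,
\]
so that $\Phi_V(\epsilon,\cdot)$ and $\Phi_W(\epsilon,\cdot)$ have the same spherical sums.

The Morse lemma gives an analytic, orientation-preserving change of variables $k=\phi(z)$, with $\phi(0)=0$, such that $\lambda_V=E_V+|z|^2$. Hence
\[
\Phi_V(\epsilon,v)=\epsilon^n\int_{|z|\le1}e^{i\phi(\epsilon z)\cdot v}\det\phi'(\epsilon z)\,dz=\epsilon^n\sum_{j\ge0}A_{V,j}(v)\epsilon^j .
\]
Each $A_{V,j}$ is a polynomial, because $\phi(0)=0$. We may assume that $\phi$ is holomorphic for $|z|<\epsilon_0$, and then the series converges for $\epsilon<\epsilon_0$ and \emph{every} $v$. Comparing coefficients, $A_{V,j}$ and $A_{W,j}$ have the same spherical sums. We apply Lemma \ref{lem:dilate} to each of these pairs and sum the series, to obtain
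\begin{equation}\label{eq:alls}
\sum_{\gamma\in\Gamma,\ |\gamma|=R}\Phi_V(\epsilon,s\gamma)=\sum_{\gamma'\in\Gamma',\ |\gamma'|=R}\Phi_W(\epsilon,s\gamma')\qquad\text{for all }s\in\R.
\end{equation}

Fix $R>0$ (the case $\gamma=0$ of the proposition being trivial), and let
\[
S_V(\epsilon,\gamma)=\max\{k\cdot\gamma:\ k\in\Omega_V(\epsilon)\}.
\]
As a function of $s$, $\Phi_V(\epsilon,s\gamma)$ is the Fourier transform of
\[
u\mapsto R^{-1}\vol_{n-1}\{k\in\Omega_V(\epsilon):\ k\cdot\gamma=u\}.
\]
Writing $S=S_V(\epsilon,\gamma)$, this function is smooth for $|u|<S$, vanishes for $|u|\geq S$, and is $\asymp(S-|u|)^{(n-1)/2}$ as $|u|$ increases to $S$. By positivity there is no cancellation between the singularities of a finite sum of such functions. Comparing singular supports, we deduce from \eqref{eq:alls} that
\[
\{S_V(\epsilon,\gamma):\ \gamma\in\Gamma,\ |\gamma|=R\}=\{S_W(\epsilon,\gamma'):\ \gamma'\in\Gamma',\ |\gamma'|=R\}.
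\]
So, given $\gamma$, there is a $\gamma'$ of the same length with $S_V(\epsilon,\gamma)=S_W(\epsilon,\gamma')$ for uncountably many $\epsilon$. Both sides are analytic on $(0,\epsilon_0)$, by the implicit function theorem, so they agree identically. For small $s>0$ we have
\[
\lambda_V^*(s\gamma)=-E_V+\sup_{0<\epsilon<\epsilon_0}\big(sS_V(\epsilon,\gamma)-\epsilon^2\big),
\]
and hence $\lambda_V^*(s\gamma)=\lambda_W^*(s\gamma')$. The proposition follows on comparing powers of $s$ in \eqref{eq:Pdef}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:dilate}]
Let $m$ be the larger of the two degrees, and let $A_m$, $A_m'$ be the homogeneous parts of degree $m$. By induction on $m$ it suffices to show that these have the same spherical sums.

By hypothesis, $\sum_\Gamma A(\gamma)e^{-|\gamma|^2/4u}=\sum_{\Gamma'}A'(\gamma)e^{-|\gamma|^2/4u}$ for all $u>0$. The covolumes are equal, so Poisson summation turns this into
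\[
\sum_{\xi\in\Gamma^*}A(i\nabla_\xi)e^{-u|\xi|^2}=\sum_{\xi\in\Gamma'^*}A'(i\nabla_\xi)e^{-u|\xi|^2}.
\]
Now $e^{u|\xi|^2}A(i\nabla_\xi)e^{-u|\xi|^2}$ is a polynomial in $u$ and $\xi$, equal to $(-2iu)^mA_m(\xi)$ plus terms of lower degree in $u$. Collecting the terms with $|\xi|=\rho$, we obtain an identity
\[
\sum_\rho c_\rho(u)e^{-u\rho^2}=0
\]
over a discrete set of $\rho\ge0$, in which the $c_\rho$ are polynomials. They all vanish, for otherwise the least $\rho$ with $c_\rho\neq0$ would dominate as $u\to\infty$. Looking at the coefficient of $u^m$, we see that $A_m$ on $\Gamma^*$ and $A_m'$ on $\Gamma'^*$ have the same spherical sums. The same argument, applied to this last pair, gives the required identity on $\Gamma$ and $\Gamma'$.
\end{proof}

Finally we prove Lemma \ref{lem:heat}. In place of the wave kernel used in \cite{ERT} we work with the Borel transform of the heat expansion, as in Harg\'e \cite{Ha}.

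\begin{proof}[Proof of Lemma \ref{lem:heat}]
Write
\begin{equation}\label{eq:Gdef}
I_V(\gamma,t)=(4\pi t)^{-n/2}e^{-|\gamma|^2/4t}\,G_V(\gamma,t).
\end{equation}
By the Feynman--Kac formula, $G_V(\gamma,t)$ is the mean over $x$ of
\begin{equation}\label{eq:FK}
\mathbb E\exp\Big(-t\int_0^1V(x+s\gamma+\sqrt{2t}\,\beta_s)\,ds\Big),
\end{equation}
where $\beta$ is a standard Brownian bridge in $\R^n$. Expanding the exponential, $G_V(\gamma,t)-1$ equals
\[
\sum_{m\ge1}(-t)^m\sum_{\xi_1+\dots+\xi_m=0}\ \prod_j\widehat V(\xi_j)\int_{0<s_1<\dots<s_m<1}e^{i\gamma\cdot\sum s_j\xi_j}e^{-t\sigma^2}ds.
\]
Here $\sigma^2$ is the variance of $\sum\xi_j\cdot\beta_{s_j}$, so that $2\sigma\le\sum|\xi_j|$. Now $t^me^{-t\sigma^2}=\int_0^\infty e^{-u/t}f_m(u)\,du$, where
\[
f_m(u)=\sum_{l\ge0}\frac{(-\sigma^2)^lu^{m-1+l}}{l!\,(m-1+l)!}=\Big(\frac{\sqrt u}{\sigma}\Big)^{m-1}J_{m-1}(2\sigma\sqrt u).
\]
The standard bound for Bessel functions gives
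\[
|f_m(u)|\le\frac{|u|^{m-1}}{(m-1)!}\,e^{2\sigma|\Im\sqrt u|}.
\]
As $V$ is analytic, $M=\sum|\widehat V(\xi)|e^{\rho|\xi|}$ is finite for some $\rho>0$. It follows that
\begin{equation}\label{eq:Borel}
G_V(\gamma,t)=1+\int_0^\infty e^{-u/t}b_V(\gamma,u)\,du,
\end{equation}
where $b_V(\gamma,\cdot)$ is holomorphic, and bounded by $Me^{2\sqrt{M|u|}}$, in the neighbourhood $|\Im\sqrt u|<\rho$ of $[0,\infty)$.

In part (2), Watson's lemma shows that $b_V(\gamma,\cdot)$ and $b_W(\gamma,\cdot)$ have the same Taylor series at $0$, and so they are equal.

For part (1), by \eqref{eq:images} and \eqref{eq:Borel}, $(4\pi t)^{n/2}\Tr e^{-tH_V(0)}$ is the Laplace transform, evaluated at $1/t$, of the measure
\[
\vol(\R^n/\Gamma)\sum_{\gamma\in\Gamma}\Big(\delta_{|\gamma|^2/4}+\mathbf 1_{u>|\gamma|^2/4}\,b_V\big(\gamma,u-|\gamma|^2/4\big)\,du\Big).
\]
This measure is therefore the same for $V$ and $W$. Its atoms show that the volumes agree, and that each sphere contains equally many points of $\Gamma$ and $\Gamma'$. Suppose that the sums of $b_V(\cdot,u)$ and $b_W(\cdot,u)$ agree, for all $u$, on every sphere of radius $<R$. Looking at the measure just to the right of $R^2/4$, we see that they agree on the sphere of radius $R$ for small $u$, and hence for all $u\ge0$ by analyticity. The result follows by induction on the discrete set of radii.
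\end{proof}

\section{Proof of Proposition \ref{prop:rank}}\label{sec:rank}

The proposition is a consequence of the following periodicity of the lowest band under analytic continuation.

\begin{lemma}\label{lem:monodromy}
Suppose that $q_{V,e}$ is not constant. Then there are a non-zero $\zeta\in\R e$ and a path in $\C^n$ from $0$ to $\zeta$ along which the germ of $\lambda_V$ continues analytically, and ends as the germ $k\mapsto\lambda_V(k-\zeta)$.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{prop:rank} assuming Lemma \ref{lem:monodromy}]
Suppose that the gradients never span $U_V$. By linear algebra over the field of rational functions, there is a non-zero polynomial map $w:U_V\to U_V$ with $w\cdot\nabla P_{V,j}=0$ for all $j$. Then $w(\pi_Vv)\cdot(2\nabla\lambda_V^*(v)-v)=0$ for small $v$, by \eqref{eq:Pdef}. Substituting $v=\nabla\lambda_V(k)$ gives
\[
w\big(\pi_V\nabla\lambda_V(k)\big)\cdot\big(2k-\nabla\lambda_V(k)\big)=0
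\]
for all small $k\in\C^n$. We continue this identity along the path of Lemma \ref{lem:monodromy}, and find that
\[
w\big(\pi_V\nabla\lambda_V(k)\big)\cdot\big(2k+2\zeta-\nabla\lambda_V(k)\big)=0
\]
for all small $k$. Subtracting, $w\cdot e$ vanishes near $0$, and hence identically. The vectors $e$ for which $q_{V,e}$ is non-constant span $U_V$, so $w=0$, a contradiction.
\end{proof}

We construct the path in the region where $\Im k$ is large and the problem becomes one-dimensional. This degeneration underlies the work of Kn\"orrer and Trubowitz \cite{KT} on planar Bloch varieties; for the principal eigenvalue see also \cite{BHN}.

Given $e$, choose $\omega\ne0$ with $\omega\cdot e=0$ and $\omega^\perp\cap\Gamma^*\subset\R e$; almost every $\omega\in e^\perp$ will do. For $z\in\C$ put
\[
\mathcal H_T(z)=H_V(ze+iT\omega)+T^2|\omega|^2=H_V(ze)+2iT\omega\cdot D .
\]
Let $\Pi$ be the orthogonal projection onto the closed span of the $e^{i\xi\cdot x}$ with $\xi\in\Gamma^*\cap\R e$, and let $\mathcal H_\infty(z)$ be the operator $\Pi H_V(ze)$ on the range of $\Pi$. This is $(-i\,d/ds+z)^2+q_{V,e}$ on a circle, or the scalar $z^2+\widehat V(0)$ if $\Gamma^*\cap\R e=\{0\}$.

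\begin{lemma}\label{lem:drift}
Let $z$ range over a compact set, and let $M$ be sufficiently large. As $T\to\infty$ we have, uniformly and in operator norm,
\[
(\mathcal H_T(z)+M)^{-1}\to(\mathcal H_\infty(z)+M)^{-1}\Pi .
\]
For real $\tau$, the principal eigenvalue of $\mathcal H_T(i\tau)$ tends to that of $\mathcal H_\infty(i\tau)$.
\end{lemma}

\begin{proof}
When $V=0$ the resolvent is diagonal, with entries $((\xi+ze)^2+2iT\omega\cdot\xi+M)^{-1}$. These are $\ll(|\xi|^2+M)^{-1}$ uniformly in $T$, and tend to $0$ if $\xi\notin\R e$, which gives the first claim in this case. The general case follows from the Neumann series.

Consequently the eigenvalues in any bounded region converge, with their algebraic multiplicities. The principal eigenvalue of $\mathcal H_T(i\tau)$ is bounded, and has the least real part of all the eigenvalues. So each of its limit points is a real eigenvalue of $\mathcal H_\infty(i\tau)$ with least real part, and this proves the second claim.
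\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:monodromy}]
Write $q=q_{V,e}$ and $\Gamma^*\cap\R e=(2\pi/p)\Z e$. By Borg's theorem some gap is open, say the $m$th. Let $E(s)$, $0\le s\le1$, be a semicircle in the upper half-plane from the bottom of the spectrum to an end of this gap, and put $z(s)=\kappa_q(E(s))$. Thus $z(0)=0$ and $z(1)=\pi m/p$. For $1\le s\le2$ put
\[
E(s)=E(2-s),\qquad z(s)=2\pi m/p-z(2-s).
\]
For all $s\in[0,2]$ we have $\mathcal D(E(s))=2\cos pz(s)$ and $\mathcal D'(E(s))\ne0$, so $E(s)$ is an algebraically simple eigenvalue of $\mathcal H_\infty(z(s))$. Let $\zeta=z(2)e\in\Gamma^*$.

By Lemma \ref{lem:drift}, if $T$ is large then $\mathcal H_T(z(s))$ has exactly one eigenvalue near $E(s)$ for each $s$. It is simple and continuous in $s$, and at $s=0$ it is the principal eigenvalue. It returns to the same value at $s=2$, since $H_V(k+\zeta)=e^{-i\zeta\cdot x}H_V(k)e^{i\zeta\cdot x}$ for all $k$.

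Now let $k$ travel in a straight line from $0$ to $iT\omega$, then along $iT\omega+z(s)e$, and then in a straight line from $\zeta+iT\omega$ to $\zeta$. On the two straight pieces we follow the principal eigenvalue, and on the middle piece the eigenvalue just found, shifted by $-T^2|\omega|^2$. This is a continuous family of algebraically simple eigenvalues of $H_V(k)$, and so provides the required continuation.
\end{proof}

\section{From the lowest band to all the bands}\label{sec:bands}

\subsection{Proof of Proposition \ref{prop:bands}, part (1)}
By analytic continuation, $\lambda_V(iy)=\lambda_W(iy)$ for all $y\in\R^n$. Given $e$, choose $\omega$ to be admissible for both lattices in Lemma \ref{lem:drift}. We deduce that, for each $\tau>0$, the principal eigenvalue of $(-i\,d/ds+i\tau)^2+q$ is the same for $q=q_{V,e}$ and $q=q_{W,e}$. This eigenvalue is the point $E$ below the spectrum at which $\kappa_q(E)=i\tau$. So the two quasi-momenta agree on a half-line, and hence everywhere. By \eqref{eq:BH}, the frequencies of $V$ on the line $\R e$ generate the same group as those of $W$. As $e$ is arbitrary, $F_V=F_W$. \qed

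\subsection{Proof of Proposition \ref{prop:bands}, part (2)}
Now $V$ and $W$ are both $\Gamma$-periodic. Fix $\gamma\in\Gamma$. We will express the small-time expansion of $G_V(\gamma,t)$, defined in \eqref{eq:Gdef}, in terms of the perturbation series for $\lambda_V(k)$. Such series are a standard tool for large real $k$ (see \cite{FKT,Ve}); we use them at
\begin{equation}\label{eq:kp}
k=\frac{i\gamma}{2h^2}+\frac ph,\qquad p\in\R^n+i\omega,\qquad h=\sqrt t\to0.
\end{equation}
Here $\omega\in\R^n$ is \emph{Diophantine}, meaning that $|\omega\cdot\eta|\gg|\eta|^{-\nu}$ for some $\nu$ and all non-zero $\eta\in\Gamma^*$.

\begin{lemma}\label{lem:expand}
There are functions $c_{V,j}(p)$, $j\ge0$, defined whenever $\Im p$ is Diophantine, with the following properties.
\begin{enumerate}
\item Each is a series
\[
c_{V,j}(p)=\sum_{\boldsymbol\eta}\frac{a_{\boldsymbol\eta}(p)}{(p\cdot\eta_1)\cdots(p\cdot\eta_l)}
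\]
over tuples $\boldsymbol\eta=(\eta_1,\dots,\eta_l)$ of non-zero vectors of $\Gamma^*$, of bounded length $l\geq 0$. The $a_{\boldsymbol\eta}$ are polynomials of bounded degree, whose coefficients decay faster than any power of $\max|\eta_i|$.
\item For Diophantine $\omega$, and $p=i\omega$ in \eqref{eq:kp}, we have the asymptotic expansion
\[
\lambda_V(k)-k^2\sim\sum_{j\ge0}c_{V,j}(i\omega)h^j.
\]
\item For Diophantine $\omega$ we have
\[
G_V(\gamma,h^2)\sim\pi^{-n/2}\int_{\R^n+i\omega}e^{-p^2}\exp\Big(-\sum_{j\ge0}c_{V,j}(p)h^{j+2}\Big)dp,
\]
where the last factor is expanded in powers of $h$ and integrated term by term.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of part (2) assuming Lemma \ref{lem:expand}]
Fix $j$ and let $c=c_{V,j}-c_{W,j}$. By Lemma \ref{lem:expand}(2), $c(i\omega)=0$ for every Diophantine $\omega$. Fix such an $\omega$, with exponent $\nu$, and fix $x\in\R^n$. We claim that $c(x+i\omega)=0$.

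Put $f(z)=c(i(\omega+zx))$ for $\Im z<0$. For real $\sigma$ we have
\begin{equation}\label{eq:cone}
|(\omega+zx)\cdot\eta|\ge|(\omega+\sigma x)\cdot\eta|\,\frac{|\Im z|}{|z-\sigma|},
\end{equation}
since the right-hand side is the distance from the real number $(\omega+\sigma x)\cdot\eta$ to the line $\R(z-\sigma)$. Taking $\sigma=0$, we see from Lemma \ref{lem:expand}(1) that $f$ is holomorphic.

For $\sigma$ in a bounded interval and $\eta$ large, the inequality $|(\omega+\sigma x)\cdot\eta|<|\eta|^{-\nu-n-1}$ forces $|x\cdot\eta|\gg|\eta|^{-\nu}$, and so holds on a set of $\sigma$ of measure $\ll|\eta|^{-n-1}$. By the Borel--Cantelli lemma, $\omega+\sigma x$ is Diophantine for almost every $\sigma$. At such $\sigma$, \eqref{eq:cone} and dominated convergence show that $f$ has the non-tangential limit $c(i(\omega+\sigma x))=0$. By the Luzin--Privalov theorem \cite{Ko}, a holomorphic function in a half-plane with non-tangential limit $0$ on a set of positive measure vanishes identically. Taking $z=-i$ proves the claim.

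Lemma \ref{lem:expand}(3) now gives $(G_V-G_W)(\gamma,t)\ll_Nt^N$ for every $N$. Hence $I_V(\gamma,\cdot)=I_W(\gamma,\cdot)$ by Lemma \ref{lem:heat}(2). This holds for all $\gamma\in\Gamma$, so by \eqref{eq:images} the operators $H_V(k)$ and $H_W(k)$ have the same heat trace, and therefore the same spectrum.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:expand}]
Fix a large integer $N$, put $K=(\log h)^2$, and let $\widetilde V$ be the part of the Fourier series of $V$ with $|\xi|\le K$. Then $\|V-\widetilde V\|_\infty$ is smaller than any power of $h$. By \eqref{eq:FK} and the stability of the principal eigenvalue, we may replace $V$ by $\widetilde V$ on the left-hand sides of (2) and (3).

Let
\[
d_\eta=(k+\eta)^2-k^2=\frac{i\gamma\cdot\eta}{h^2}+\frac{2p\cdot\eta}h+|\eta|^2 .
\]
Suppose that $0<|\eta|\le NK$ and $h$ is small. If $\gamma\cdot\eta\ne0$ then $|\gamma\cdot\eta|\ge2\pi$, and so $|\Im(h^2d_\eta)|\ge1$. Otherwise $|\Im(hd_\eta)|\gg|\eta|^{-\nu}$. In both cases
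\begin{equation}\label{eq:denom}
|\Im d_\eta|\ge h^{-1/2}.
\end{equation}
The Rayleigh--Schr\"odinger coefficients $\mu_m=\mu_m(k)$ and $\psi_m$, for $m\le N$, are defined as follows. We take $\psi_0=1$. For $m\ge1$, $\mu_m$ is the mean of $\widetilde V\psi_{m-1}$, while $\psi_m$ has mean zero and
\[
\widehat\psi_m(\eta)=\frac1{d_\eta}\Big(\sum_{l=1}^{m-1}\mu_l\widehat\psi_{m-l}(\eta)-(\widetilde V\psi_{m-1})^\wedge(\eta)\Big)\qquad(\eta\ne0).
\]
By induction, $\mu_m$ is a sum over $\xi_1,\dots,\xi_m$, of length at most $K$, of $\prod\widehat V(\xi_i)$ times a sum of $O_m(1)$ terms. Each term is a product of $m-1$ factors $\pm1/d_\eta$, where each $\eta$ is a non-zero sum of some of the $\xi_i$. The Fourier coefficients of $\psi_m$ have the same form, with $m$ factors.

We expand each factor as a finite geometric series in $h$, with remainder, starting from
\[
\frac1{d_\eta}=\frac{h^2}{i\gamma\cdot\eta+2hp\cdot\eta+h^2|\eta|^2}\qquad\text{or}\qquad\frac1{d_\eta}=\frac h{2p\cdot\eta+h|\eta|^2},
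\]
according as $\gamma\cdot\eta\ne0$ or $\gamma\cdot\eta=0$. By the lower bounds preceding \eqref{eq:denom}, the coefficients and the implied constants in the remainders are bounded by polynomials in $|p|$ and $|\eta|$. As $\widehat V$ decays exponentially, we may sum over the $\xi_i$ and drop the restriction $|\xi_i|\le K$ from the coefficients. This gives
\begin{equation}\label{eq:mu}
\mu_m\sim\sum_{j\ge m-1}\mu_{m,j}(p)h^j,
\end{equation}
where the coefficients and the implied constants grow polynomially on $\R^n+i\omega$. We put $c_{V,j}=\sum_{m\le j+1}\mu_{m,j}$, which has the form stated in (1).

Now let $p=i\omega$. Then all the $\mu_m$ and $\psi_m$ are real. By \eqref{eq:denom}, $\psi=\sum_{m\le N}\psi_m$ satisfies, uniformly on the torus,
\[
\psi=1+O(h^{1/2})\qquad\text{and}\qquad\Big(H_{\widetilde V}(k)-k^2-\sum_{m\le N}\mu_m\Big)\psi=O(h^{N/2}).
\]
Integrating against the positive principal eigenfunction of the adjoint operator gives $\lambda_{\widetilde V}(k)=k^2+\sum_{m\le N}\mu_m+O(h^{N/2})$. Since $N$ is arbitrary, (2) follows.

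For (3) we introduce a coupling constant $z$, and write $[z^m]$ for the $m$th Taylor coefficient. We claim that, for $m\le N$ and $k$ as in \eqref{eq:kp},
\begin{equation}\label{eq:trace}
[z^m]\Tr e^{-tH_{z\widetilde V}(k)}=\sum_{\xi\in\Gamma^*}e^{-t(k+\xi)^2}\,[z^m]\exp\Big(-t\sum_{l\le N}z^l\mu_l(k+\xi)\Big).
\end{equation}
Both sides are continuous in $k$ near our point, by \eqref{eq:denom}, so we may assume that $\Im k\cdot\eta\ne0$ for all non-zero $\eta\in\Gamma^*$. Restrict the matrix of $H_{z\widetilde V}(k)$ to the frequencies $|\xi|\le X$. At $z=0$ it is diagonal with distinct entries, so its eigenvalues are power series in $z$. For $|\xi|\le X-NK$, the eigenvalue starting at $(k+\xi)^2$ has coefficients $\mu_l(k+\xi)$ for $l\le N$. For the remaining $\xi$ these coefficients are bounded independently of $X$, because the imaginary parts of the denominators do not depend on $\xi$. Summing $e^{-t\lambda}$ over the eigenvalues $\lambda$ and letting $X\to\infty$, we obtain \eqref{eq:trace} from the Gaussian decay of $e^{-t(k+\xi)^2}$.

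The left-hand side of \eqref{eq:trace} is entire and $\Gamma^*$-periodic in $k$. We may therefore shift the contour in \eqref{eq:inverse} to that in \eqref{eq:kp}, and unfold the sum over $\xi$, using $e^{i\xi\cdot\gamma}=1$. Since $ik\cdot\gamma-tk^2=-|\gamma|^2/4t-p^2$, the result is
\[
[z^m]G_{z\widetilde V}(\gamma,h^2)=\pi^{-n/2}\int_{\R^n+i\omega}e^{-p^2}\,[z^m]\exp\Big(-h^2\sum_{l\le N}z^l\mu_l(k)\Big)dp .
\]
We sum over $m\le N$ and insert \eqref{eq:mu}. The terms with $m>N$ contribute $O(h^{2N})$ to $G_{\widetilde V}(\gamma,h^2)$, by \eqref{eq:FK}. They affect the formal series in (3) only beyond order $h^N$, since the expansion of $h^2\mu_l$ starts at order $h^{l+1}$. This proves (3).
\end{proof}

\section{Can $g$ be taken to preserve the lattice?}\label{sec:best}

The hypothesis of Corollary \ref{cor:primitive} cannot be dropped, even when $\Gamma=\Gamma'$. The following is a variation on Milnor's example.

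\begin{proposition}
There are a lattice $\Gamma\subset\R^{32}$ and isospectral trigonometric polynomials $V,W$ on $\R^{32}/\Gamma$ such that, for every $g\in O(32)$ with $g\Gamma=\Gamma$, the Floquet spectra of $V$ and $W\circ g$ are different.
\end{proposition}

\begin{proof}
Let $\Gamma=\Gamma_1\oplus\Gamma_2$, where $\Gamma_1=E_8\oplus E_8$ and $\Gamma_2=D_{16}^+$ are the two even unimodular lattices of rank $16$. Then $\Gamma^*=2\pi\Gamma$. Choose roots (vectors of squared length $2$) $\alpha_1\in\Gamma_1$ and $\alpha_2\in\Gamma_2$, and put
\[
V(x)=\cos(2\pi\alpha_1\cdot x),\qquad W(x)=\cos(2\pi\alpha_2\cdot x).
\]
The operator $H_V(0)$ is the direct sum of its restrictions to the frequency sets $2\pi(\xi+\Z\alpha_1)$, where $\xi$ runs over the vectors of $\Gamma$ with $\xi\cdot\alpha_1\in\{0,1\}$. The matrix of each restriction depends only on $|\xi|^2$ and $\xi\cdot\alpha_1$. The same holds for $W$ and $\alpha_2$.

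Witt \cite{Wi} proved that $\Gamma_1$ and $\Gamma_2$ contain equally many pairs of vectors with any given Gram matrix. Each has $480$ roots, which form one orbit under its automorphism group. Hence the number of $\xi\in\Gamma_i$ with prescribed values of $|\xi|^2$ and $\xi\cdot\alpha_i$ is the same for $i=1$ and $i=2$. The complementary summands have the same theta series, so this remains true for $\xi\in\Gamma$. Thus $V$ and $W$ are isospectral.

If $g\Gamma=\Gamma$ and $W\circ g$ had the same Floquet spectrum as $V$, then $g\alpha_1=\pm\alpha_2$ by Proposition \ref{prop:bands}(1). This is impossible, because $\alpha_1$ lies in a component of type $E_8$ of the root system of $\Gamma$, and $\alpha_2$ in one of type $D_{16}$.
\end{proof}

\end{document}
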